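\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}{Corollary}
\renewcommand{\thecoro}{\Alph{coro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\sw}{\mathsf w}
\newcommand{\su}{\mathsf u}
\newcommand{\sfs}{\mathsf s}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{Wandering Fatou components with universal limit functions}
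\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Fatou component of a polynomial automorphism of $\C^2$ can wander without shrinking. For every Jacobian $0<|b|<1$, we find a locally dense set of H\'enon maps with a wandering component $U$ and a holomorphic disk $D$ in the Julia set such that every map $U\to D$ which is a limit of polynomial automorphisms is a limit of iterates. Any two distinct points of $U$ form a Li--Yorke pair. A real version also holds. Conversely, we show that every wandering component of every dissipative polynomial automorphism shrinks outside a set of times of zero Banach density, so that all its points have the same statistical behavior. The construction uses two simultaneous chains of renormalizations, selected by the method of Berger and Biebler.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction: State of the art and main results}

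This paper is about the dynamics inside a wandering Fatou component of a polynomial automorphism of $\C^2$. We first show that it can be very rich from the topological point of view, and then that it is always trivial from the statistical one. An outline of the proofs ends the introduction.

\subsection{Limit functions of wandering Fatou components}
A H\'enon map is an automorphism
\[f_p:(x,y)\in\C^2\mapsto (p(x)-by,\ x),\qquad \deg p\ge2,\quad b\ne0 .\]
Let $f$ be a composition of H\'enon maps. It is \emph{dissipative} if its Jacobian has modulus less than $1$. Let $K^\pm$ be the sets of points with bounded forward and backward orbit, $K=K^+\cap K^-$ and $J=\partial K^+\cap\partial K^-$. We use the following facts from \cite{FM,BS}. The sets $K^\pm$ are closed and $K$ is compact. A forward orbit is either bounded or tends to infinity, and escaping is an open condition on the point and the map. On a compact subset of $K^+$, the iterates are uniformly bounded and accumulate only on $K$. If $f$ is dissipative, then $K^-$ has zero volume; for a real map the same argument shows that $K^-\cap\R^2$ has zero area.

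By a \emph{Fatou component} we mean a component $U$ of the interior of $K^+$. It is \emph{wandering} if it is not periodic. A \emph{limit function} on $U$ is a locally uniform limit of iterates $f^{n_k}|U$ with $n_k\to\infty$.

In one variable, rational maps have no wandering components \cite{Su}, and on those of entire maps every limit function is constant. The first wandering component of a polynomial map of $\C^2$ was found in \cite{ABDPR}, and that of a polynomial automorphism of $\C^4$ in \cite{HP}. For H\'enon maps the problem was solved by Berger and Biebler \cite{BB}, following a scenario of Colli--Vargas \cite{CV} and Kiriki--Soma \cite{KS}. This scenario traps an open set in a sequence of smaller and smaller boxes, so all the limit functions it produces are constant. Non-constant limit functions were obtained for non-invertible skew products, on Fatou disks in \cite{ABP} and on wandering components in \cite{AB}. These works use parabolic implosion with two neutral directions, which a dissipative map of $\C^2$ does not have. To our knowledge, the following was open.

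\begin{question}
Are all the limit functions on a wandering Fatou component of a H\'enon map constant?
\end{question}

The answer is negative in a strong sense. Throughout, $\F$ is $\R$ or $\C$.

\begin{theo}\label{thmA}
Let $b\in\F$ with $0<|b|<1$. There are $d\ge2$ and a nonempty open set $\cU$ of polynomials of degree $d$ over $\F$ such that, for a dense set of $p\in\cU$, the map $f_p$ has a wandering Fatou component $U$ and an embedded holomorphic disk $D\subset J$ satisfying:
\begin{enumerate}
\item $U$ is a bidisk centered at a point of $\F^2$, and it is disjoint from $K^-$;
\item $D$ lies in the unstable manifold of a saddle fixed point;
\item a holomorphic map $U\to D$ is a limit function if and only if it is a locally uniform limit of polynomial automorphisms of $\C^2$ with coefficients in $\F$.
\end{enumerate}
\end{theo}

The condition in (3) is obviously necessary, so the set of limit functions with values in $D$ is as large as it can be. When $\F=\C$, it contains every map $U\to D$ which is a holomorphic function of a linear form.

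Item (1) shows that a wandering component can be bounded and can miss every unstable manifold. These two questions appear in Bedford's list \cite[Problems 1 and 3]{Bed}; bounded wandering components were known for transcendental automorphisms \cite{BT}. The same $\cU$ works for all Jacobians close to $b$ (Remark \ref{openb}). Hence the case $\F=\C$ also gives the local density of wandering components among complex automorphisms, conjectured in \cite{BB}.

\subsection{Stable components and statistical behavior}
In \cite{BB} a point is called \emph{stable} if the orbits of all nearby points are asymptotic to its own, and the Fatou components built there are components of the set of stable points. Ours contain no stable point.

\begin{coro}\label{corA}
In Theorem \ref{thmA}, any two distinct points $z,z'\in U$ satisfy
\[\liminf_{n\to\infty}|f_p^n(z)-f_p^n(z')|=0<\limsup_{n\to\infty}|f_p^n(z)-f_p^n(z')|.\]
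In particular, a locally dense set of area contracting real H\'enon maps have an open scrambled set in $\R^2$.
\end{coro}

In contrast, measurable scrambled sets of smooth multimodal interval maps with non-flat critical points have zero length \cite{BJ}.

One may wonder whether two points of the same wandering component can also have different statistics. Our second result says that they never do.

\begin{theo}\label{thmB}
Let $U$ be a wandering Fatou component of a dissipative composition $f$ of H\'enon maps. For every compact set $C\subset U$ and every $\varepsilon>0$, the set $\{n\ge0:\diam f^n(C)\ge\varepsilon\}$ has upper Banach density zero.
\end{theo}

The Wasserstein distance between the empirical measures $\frac1n\sum_{i<n}\delta_{f^i(z)}$ of two points $z,z'$ is at most $\frac1n\sum_{i<n}|f^i(z)-f^i(z')|$. This gives:

\begin{coro}
The empirical measures of all the points of $U$ have the same limit set. In particular, either all the points of $U$ have historic behavior or none has.
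\end{coro}

By Theorem \ref{thmA}, the exceptional set of times in Theorem \ref{thmB} can be infinite. Two limitations should be noted. The degree in Theorem \ref{thmA} is large and not explicit. Also, we do not settle whether wandering components can occur on an open set, or on a set of positive measure, of H\'enon maps.

\subsection{Outline of the proof and organization of the paper}
We consider H\'enon maps with a thick horseshoe and many folds. A \emph{chain} is an itinerary which visits the folds at geometrically growing time intervals. As in \cite{BB}, we keep the most recent visits in position by means of as many parameters, and the older visits tolerate the resulting perturbations. The renormalization of composed folds goes back to \cite{Be}. Unlike \cite{BB}, we choose the scales so that the renormalized maps preserve area. They can then be made to approximate any polynomial automorphism of Jacobian one, in the spirit of Turaev \cite{Tu}.

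It is not hard to end a chain by expanding an open set $B$ to a set of definite size, close to an unstable disk $D$. The difficulty is to do so infinitely often. After such a return, $B$ follows $D$ for a long time, so the orbit of $D$ must be controlled as well, and $B$ must later be separated from it.

Our solution is to run two chains at once. The first carries both $B$ and $D$. Deep in this chain we apply a renormalized automorphism which pulls them apart. We then end the chain, sending $B$ close to $D$ by a prescribed map and sending $D$ to the entrance of the second chain. Since $B$ now follows $D$, it also enters the second chain. The parameters freed by the first chain are used to start a third one, and we repeat.

Section \ref{sec1} isolates the property needed for this argument and deduces Theorem \ref{thmA} from it. Section \ref{sec2} defines the family, Section \ref{sec3} gives the normal form along a chain, and Section \ref{sec4} selects the parameters. Section \ref{sec5} proves Theorem \ref{thmB} and is independent of the others.

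\setcounter{section}{0}
\section{The steering property}\label{sec1}

In Sections \ref{sec1}--\ref{sec4} we fix $\F$ and $b$, and all polynomial maps have coefficients in $\F$. We write $\D_r=\{\zeta\in\C:|\zeta|<r\}$ and $\D=\D_1$. When $\F=\R$, Runge's theorem will be applied only to data which are symmetric under conjugation, so the approximating polynomials can be taken real.

\subsection{Steering systems}
A \emph{variable} is the first component of a polynomial automorphism of $\C^2$. By rescaling the second component, this automorphism can be taken of Jacobian $1$. If $(h,h')$ is an automorphism, $G$ is a polynomial and $\varepsilon\neq0$, then $(G\circ h+\varepsilon h',h)$ is an automorphism. Hence:

\begin{fact}\label{fact}
If $h$ is a variable and $G$ is a polynomial, then $G\circ h$ is a locally uniform limit of variables.
\end{fact}

Let $\cU$ be a nonempty open set of polynomials of degree $d\ge2$. Assume that $f_p$ has a saddle fixed point $O_p\in\F^2$, with unstable eigenvalue $\mu_p\in\F$, depending continuously on $p\in\cU$. Its unstable manifold is the image of the injective entire immersion $\psi_p:\C\to\C^2$ such that
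\[f_p\circ\psi_p(\zeta)=\psi_p(\mu_p\zeta),\qquad \psi_p(\zeta)=O_p+(\zeta,\zeta/\mu_p)+O(\zeta^2).\]
The map $\psi_p$ depends continuously on $p$, and $\psi_p^{-1}(\F^2)=\F$.

\begin{definition}
A \emph{steering system} on $\cU$ is a set $\cS$ of triples $(p,E,E')$, where $p\in\cU$ and $E,E'\subset\C^2$ are open, with the following properties.
\begin{itemize}
\item[$(\mathbf H_1)$] The polynomials occurring in $\cS$ are dense in $\cU$. For each triple, both $E$ and $E'$ meet $\psi_p(\F)$.
\item[$(\mathbf H_2)$] Let $(p,E,E')\in\cS$ and $n\ge0$. Let $C\subset f_p^{-n}(E)$ and $C'\subset E'$ be compact, let $h$ be a variable and let $\varepsilon>0$. Then there are $(\tilde p,\tilde E,\tilde E')\in\cS$ and $N>1/\varepsilon$ such that
\[\|\tilde p-p\|<\varepsilon,\qquad C'\subset\tilde E,\qquad \sup_C|f_{\tilde p}^N-\psi_p\circ h|<\varepsilon .\]
\end{itemize}
\end{definition}

\begin{theorem}[Main]\label{main}
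For every $b\in\F$ with $0<|b|<1$, some such open set $\cU$ carries a steering system.
\end{theorem}

We prove this in Sections \ref{sec2}--\ref{sec4}. Let us first deduce Theorem \ref{thmA}.

\subsection{Proof of Theorem \ref{thmA} and Corollary \ref{corA}}
Fix $(p_0,E_0,E_0')\in\cS$. All the polynomials chosen below can be taken as close to $p_0$ as we wish, which will give the density statement.

Choose a bidisk $B$ centered in $\F^2$ such that $\bar B\subset E_0\setminus K^-$ and the first projection of $\bar B$ misses that of $O_{p_0}$. Choose $\zeta_0\in\F$ and $\rho>0$ such that $\varphi_p(\zeta):=\psi_p(\zeta_0+\rho\zeta)$ satisfies $\varphi_{p_0}(\bar\D)\subset E_0'$ and has a first component which is injective on $\D_2$. We stay close enough to $p_0$ that the disjointness conditions persist and this component remains injective on $\bar\D$. Put $D_p=\varphi_p(\D)$.

Call a variable \emph{small} if its modulus is less than $1$ on $\bar B$. Fix a sequence $(g_k)_{k\ge0}$ of small variables such that every small variable is a uniform limit on $\bar B$ of a subsequence.

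\begin{lemma}\label{large}
For $p$ close to $p_0$, every small variable $g$ is a uniform limit on $\bar B$ of small variables $h$ with $|h(O_p)|>3$.
\end{lemma}
\begin{proof}
After precomposing $g$ with a generic linear map close to the identity, we may assume that it is non-constant on the vertical line through $O_p$. Now precompose with $(x,y+P(x))$. By Runge's theorem, $P$ can be taken small on the projection of $\bar B$ and arbitrarily large at that of $O_p$.
\end{proof}

\noindent{\bf Step 1: Induction.} Put $h_0=g_0$. For $k\ge1$ we construct a triple $(p_k,E_k,E_k')\in\cS$, integers $N_k>N_k'\ge0$ and a small variable $h_k$ which is $1/k$-close to $g_k$ on $\bar B$. With $f=f_{p_k}$ and $D=D_{p_k}$, we require:
\begin{itemize}
\item[(a)] $f^{N_k}(\bar B)\cup f^{N_k'}(\bar D)\subset E_k$;
\item[(b)] $h_k$ maps $f^{N_k'-N_k}(\bar D)$ into an open disk $\Delta_k$ of radius $1$, centered at a point of $\F$ of modulus greater than $3$;
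\item[(c)] some iterate $f^{r_k}$ with $r_k\ge k$ is $1/k$-close to $\varphi_{p_{k-1}}\circ h_{k-1}$ on $\bar B$.
\end{itemize}

To pass from $k\ge 0$ to $k+1$, we first choose $h_{k+1}$ by Lemma \ref{large}, and center $\Delta_{k+1}$ at $h_{k+1}(O_{p_k})$. If $\tilde p$ is close to $p_k$ and $N$ is large, then $f_{\tilde p}^{-N}(\bar D_{\tilde p})$ is close to $O_{p_k}$. So (b) will hold at rank $k+1$ as soon as $p_{k+1}$ is close to $p_k$ and $N_{k+1}-N'_{k+1}$ is large.

For $k=0$, apply $(\mathbf H_2)$ with $C=\bar B$, $n=0$, $h=\zeta_0+\rho h_0$, and a compact neighborhood $C'\subset E_0'$ of $\bar D_{p_0}$. For small $\varepsilon$, the resulting triple satisfies (a)--(c) with $N_1=r_1=N$ and $N_1'=0$.

Let $k\ge1$. By (a) and (b), the set $f^{N_k'-N_k}(\bar D)$ has a compact neighborhood $L$ with $f^{N_k}(L)\subset E_k$ and $h_k(L)\subset\Delta_k$. By $(\mathbf H_1)$, there is a closed ball $C'\subset E_k'$ centered at a point $\psi_{p_k}(\zeta_*)$ with $\zeta_*\in\F$. By Runge's theorem and Fact \ref{fact}, there are variables $h$ arbitrarily close to $\zeta_0+\rho h_k$ on $\bar B$ and to $\zeta_*$ on $L$.

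Apply $(\mathbf H_2)$ to such an $h$, with $C=\bar B\cup L$ and $n=N_k$. We obtain a triple $(p_{k+1},E_{k+1},E'_{k+1})$ and a large $N$ such that $\tilde f=f_{p_{k+1}}$ satisfies $\tilde f^N(L)\subset C'\subset E_{k+1}$, while $\tilde f^N$ is arbitrarily close to $\varphi_{p_k}\circ h_k$ on $\bar B$. This gives (c) with $r_{k+1}=N$.

Both $\tilde f^N(\bar B)$ and $\bar D_{p_{k+1}}$ lie in an arbitrarily small neighborhood of $\bar D$. As $L$, $N_k$ and $N_k'$ were fixed beforehand, we may assume that $\tilde f^{N_k'-N_k}$ maps this neighborhood into $L$. Then (a) and (b) hold with
\[N'_{k+1}=N+N_k'-N_k,\qquad N_{k+1}=N+N'_{k+1}.\]

\noindent{\bf Step 2: The limit map.} We take the perturbations so small that $p_k$ converges to some $p\in\cU$ for which each of the estimates (c) still holds, with $2/k$ in place of $1/k$. Put $f=f_p$, $\varphi=\varphi_p$ and $D=D_p$. Then, for every small variable $g$, the map $\varphi\circ g$ is a uniform limit on $\bar B$ of iterates $f^n$ with $n\to\infty$. Thus $\bar B\subset K^+$. Let $U$ be the Fatou component containing $B$.

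Let $X,Y$ be affine coordinates over $\F$ in which $B=\D^2$. By Fact \ref{fact} and Vitali's theorem, the entire maps $\varphi(0)$, $\varphi(X^n/2)$ and $\varphi(Y^n/2)$, $n\ge1$, are limit functions on $U$. They send $U$ into $K$.

Suppose that $|X|>1$ somewhere on $U$. Then, for large $n$, the set $X^n(U)$ contains a circle centered at $0$ whose radius tends to infinity with $n$. By the maximum principle $\varphi$ would be bounded on $\C$, which is absurd. The same holds for $Y$. Hence $U=B$.

A constant limit function on a periodic component is a periodic point. The point $\varphi(0)$ is not periodic: we have $\zeta_0\ne0$, since we may choose it so, and $O_p$ is the only periodic point of its unstable manifold. Hence $U$ is wandering.

Limit functions on a wandering component omit the interior of $K^+$, for otherwise infinitely many images of $U$ would be the same component. The images of $\varphi(rX)$, $0<r<1$, cover $D$, so $D\subset\partial K^+\cap K^-=J$. We have proved (1) and (2). The limit functions $\varphi(0)$, $\varphi(X/2)$ and $\varphi(Y/2)$ give Corollary \ref{corA}.

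\smallskip\noindent{\bf Step 3: All the limit functions.} Let $\varphi\circ h:U\to D$ be a locally uniform limit of polynomial automorphisms, and let $\varphi_1$ be the first component of $\varphi$. Then $\varphi_1\circ h$ is a locally uniform limit of variables. By Runge's theorem, $\varphi_1^{-1}$ is a locally uniform limit of polynomials on the simply connected domain $\varphi_1(\D)$. By Fact \ref{fact}, $h$ is therefore a locally uniform limit of variables on $B$.

For $0<r<1$, the function $h_r=r\,h(rX,rY)$ is then a uniform limit on $\bar B$ of small variables, so $\varphi\circ h_r$ is a limit function. Letting $r\to1$ proves (3). \qed

\section{A family of H\'enon maps with robust tangencies}\label{sec2}

\subsection{The model}
Put $\kappa=4/|b|$. Let $\epsilon>0$ be small depending on $b$, and put $M=100/\epsilon$. A \emph{letter} is a point $a$ of $\epsilon\Z$ (if $\F=\R$) or of $\epsilon\Z[i]$ (if $\F=\C$) with $|a|\le3/2$. It is \emph{slow} if $\operatorname{Re}a/\epsilon$ is even, and \emph{fast} otherwise. We put $M_a=M$ for slow letters and $M_a=\kappa M$ for fast ones. Each point of $\F\cap\bar\D$ is $2\epsilon$-close to a letter of each kind. Let $\Delta_a$ be the closed disk of center $a$ and radius $\epsilon/3$.

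Define
\begin{equation}\label{const}
\ell=3\log(\sqrt\kappa M)-\log|b|,\qquad \beta=1-\frac{\log|b|}{\ell}>1,
\end{equation}
and fix a multiple $q'\ge20$ of $10$ such that
\begin{equation}\label{defq}
\beta^{q'-20}>40\,\ell .
\end{equation}
Put $q=2q'$ and $Q=100q$. For $1\le j\le q$, the \emph{fold} $F_j$ is the closed disk of center $\xi_j=2+j/q$ and radius $1/(3q)$. The disks $\Delta_a$ and $F_j$ are pairwise disjoint and lie in $\D_{7/2}$. On their union we define
\[p_*(x)=M_a(x-a)\ \text{ on }\Delta_a,\qquad p_*(x)=Q(x-\xi_j)^2+v_j\ \text{ on }F_j,\]
where the constants $v_j\in\F$ will be chosen below. We consider holomorphic functions $p$ with $\|p-p_*\|_{C^2}\le1$ on these disks, and real if $\F=\R$. In this section, the constants in $O(\cdot)$ are absolute.

\subsection{Implicit representations}
We describe the horseshoe by the formalism of \cite{PY}. An orbit $(x_k,x_{k-1})_k$ of $f_p$ is a solution of
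\begin{equation}\label{orbit}
p(x_k)=x_{k+1}+bx_{k-1}.
\end{equation}

\begin{lemma}\label{words}
Let $\sw=a_1\cdots a_n$ be a word and $u,v\in\D_4$. The equations \eqref{orbit} for $1\le k\le n$, with $x_0=u$ and $x_{n+1}=v$, have a unique solution such that $x_k\in\Delta_{a_k}$. It is holomorphic in $(u,v,p)$ and satisfies $|x_k-a_k|\le\epsilon/10$. Put $A_\sw(u,v)=x_1$, $B_\sw(u,v)=x_n$ and $\sigma_\sw=\partial_vA_\sw$. Then $f_p^n(A_\sw,u)=(v,B_\sw)$, and:
\begin{enumerate}
\item $\sigma_\sw\neq0$ and $\partial_uB_\sw=b^n\sigma_\sw$.
\item The derivatives of $A_\sw$ and $B_\sw$ in $u$ and $v$ are at most $2/M$. Their derivatives in $p$ in a direction $e$ are at most $(2/M)\sup_{\bigcup\Delta_a}|e|$.
\item The derivatives of $\log\sigma_\sw$ in $u$ and $v$ are $O(M^{-2})$. Its derivative in a direction $e$ is $O(n\|e\|_{C^1})$.
\item We have $\sigma_a=M_a^{-1}(1+O(1/M))$ and $\sigma_{\sw\sw'}=\sigma_\sw\sigma_{\sw'}(1+O(1/M))$, whatever the points at which these functions are evaluated.
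\item If $\sw$ begins with a word $\sfs$ of length $m$, then $|A_\sw(u,v)-A_\sfs(u,v')|\le8e^{-m}$. If it ends with a word $\su$ of length $m$, then $|B_\sw(u,v)-B_\su(u',v)|\le8e^{-m}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The solution is the fixed point of the contraction
\[(x_k)_k\mapsto\Big(a_k+\frac{x_{k+1}+bx_{k-1}-(p-p_*)(x_k)}{M_{a_k}}\Big)_k ,\]
whose $k$-th component is $9/M$-close to $a_k$.

Let $T$ be the tridiagonal matrix with $p'(x_k)$ on the diagonal, $-1$ above it and $-b$ below it. Differentiating \eqref{orbit} shows that $T\,dx$ is the vector $(b\,du,0,\dots,0,dv)-(e(x_k))_k$. The inverse of $T$ has norm at most $2/M$ on both $\ell^1$ and $\ell^\infty$, which gives (2). Cramer's rule gives $\sigma_\sw=1/\det T$ and (1).

Item (3) follows from $|p''|\le1$ and
\[d\log\det T=\sum_k(T^{-1})_{kk}\big(p''(x_k)\,dx_k+e'(x_k)\big).\]
Let $T_1$ and $T_2$ be the diagonal blocks of $T$ corresponding to a decomposition $\sw\sw'$. The Schur complement formula gives $\det T=\det T_1\det T_2\,(1+O(M^{-2}))$. Together with (3), this yields (4).

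Finally, $A_\sw(u,v)=A_\sfs(u,x_{m+1})$ and $|\sigma_\sfs|\le e^{-m}$ by (4). This proves the first part of (5), and the second is symmetric.
\end{proof}

By Cauchy's inequalities, the derivatives of any fixed order of $A_\sw$ and $B_\sw$ are bounded on $\D_{7/2}^2$ independently of $\sw$, and (2) and (5) extend to them up to constants.

The letter $0$ is slow. It gives a saddle fixed point $O_p=(x_O,x_O)$ with $x_O\in\Delta_0\cap\F$. By (5), the functions $B_{0^i}(u,v)$ converge, as $i\to\infty$, to a function $B_\infty(v)$. The curve $\{(v,B_\infty(v))\}$ consists of the points whose past is coded by zeros, and is a local unstable manifold of $O_p$.

\subsection{A gap lemma}
Let $G$ be holomorphic on $F_j$ with $|G'|,|G''|\le1$. By the contraction principle, $p-G$ has a unique critical point in $F_j$, and this point is $1/Q$-close to $\xi_j$. Along a segment from $G_0$ to $G_1$, the derivative of the critical value is the value of $G_0-G_1$ at the critical point. Given two words $\su,\sfs$, let $V_j(\su,\sfs)$ be the critical value of
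\begin{equation}\label{crit}
z\in F_j\mapsto p(z)-bB_\su(0,z)-A_\sfs(z,0).
\end{equation}
It measures the failure of tangency, at the fold $F_j$, between the unstable curve coded by $\su$ and the stable curve coded by $\sfs$. The next lemma is an elementary version of Newhouse's gap lemma \cite{Ne}; see \cite{Bu,Bi} for earlier complex versions.

\begin{lemma}\label{gap}
There are $v_1,\dots,v_q\in\F$ and $\tau\in(0,1)$ with the following property. If $\|p-p_*\|_{C^2}<\tau$, then for all $j$ and $m\ge1$ there are words $\su,\sfs$ of length $m$ with $|V_j(\su,\sfs)|\le17e^{-m}$.
\end{lemma}
\begin{proof}
Write $V=V_j$, $\sigma=\sigma_\sfs(0,0)$ and $\lambda=b^{|\su|+1}\sigma_\su(0,0)$. For a letter $a$, we have $A_{\sfs a}(z,0)=A_\sfs(z,x)$ with $|x-a|\le\epsilon/10$, and similarly for $B_{a\su}$. By Lemma \ref{words}(1),(3) and the above remark on critical values,
\[|V(\su,\sfs a)-V(\su,\sfs)+\sigma a|\le\epsilon|\sigma|,\qquad |V(a\su,\sfs)-V(\su,\sfs)+\lambda a|\le\epsilon|\lambda| .\]
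Call $(\su,\sfs)$ \emph{good} if $|V(\su,\sfs)|<|\sigma|$ and the ratio $r=|\lambda/\sigma|$ lies in $(\kappa^{-2}\sqrt\epsilon,\ \kappa^2\sqrt\epsilon)$.

Let $(\su,\sfs)$ be good. We can choose a letter $a$ of either kind such that $|V(\su,\sfs a)|\le3\epsilon|\sigma|\le|\lambda|$. We can then choose $a'$ of either kind such that
\[|V(a'\su,\sfs a)|\le3\epsilon|\lambda|\le3\kappa^2\epsilon^{3/2}|\sigma|<|\sigma_{\sfs a}| .\]
Here we used that $\epsilon$ is small and $|\sigma_{\sfs a}|\ge\epsilon|\sigma|/(200\kappa)$. In this process $r$ is multiplied by $|b|(M_a/M_{a'})(1+O(1/M))$. If $r<\sqrt\epsilon$, take $a$ fast and $a'$ slow; the factor is then close to $4$. Otherwise take $a$ slow and $a'$ fast; the factor is then close to $4\kappa^{-2}<1/4$. In both cases $(a'\su,\sfs a)$ is good.

Starting from any pair, the same rule for the kinds of the letters brings $r$ into the required interval after finitely many steps. Fix a pair $(\su_0,\sfs_0)$ so obtained for $p_*$, and choose $v_j$ such that $V_j(\su_0,\sfs_0)=0$ for $p_*$. If $\tau$ is small, this pair is good for all $j$ and all $p$ under consideration. So there are good pairs of arbitrarily long words. Keep the last $m$ letters of $\su$ and the first $m$ letters of $\sfs$, and apply Lemma \ref{words}(5).
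\end{proof}

By Runge's theorem, we can fix $d$ such that
\[\cU=\{p\in\F[x]:\ \deg p=d,\ \|p-p_*\|_{C^2}<\tau\}\]
is nonempty, and such that there are polynomials $e_1,\dots,e_q$ of degree less than $d$ with
\begin{equation}\label{ej}
\|e_j-1_{F_j}\|_{C^2}\le\frac1{100q}\quad\text{on the union of all the disks.}
\end{equation}
This bounded open set is the one of Theorem \ref{main}.

\begin{remark}\label{openb}
The above conditions on $b$ are open if $\kappa$, $M$, $q$ and $p_*$ are kept fixed and $\tau$ is reduced. So one set $\cU$ serves for all Jacobians close to $b$.
\end{remark}

\section{Normal form along a chain}\label{sec3}

From now on, constants may depend on $b$ and $\cU$, but not on the words or on the index $t$. Define
\[J_0=e^{-10\ell},\qquad n_t=\lfloor-\ell^{-1}\log|J_t|\rfloor,\qquad J_{t+1}=b^{n_t+1}J_t .\]
Then $n_{t+1}/n_t\to\beta$. A quantity is \emph{negligible} if it is $O(e^{-cn_t})$ for a fixed $c>0$. It remains so after multiplication by $e^{O(t)}$ or by $n_t$.

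\begin{definition}
A \emph{link} of index $t$ consists of a fold $F_j$, a point $z_t\in F_j\cap\F$, an incoming word $\sw_t^-$, an outgoing word $\sw_t$, points $z_t^\pm\in\D_{7/2}\cap\F$, and scales $\gamma_t,\omega_t\in\F$ with $\gamma_t\omega_t=J_t$. We put
\[\Phi_t(z)=p(z)-bB_{\sw_t^-}(z_t^-,z)-A_{\sw_t}(z,z_t^+).\]
Let $P_t$ be the Taylor polynomial of degree $2$ of $u\mapsto B_{\sw_t^-}(z_t^-,z_t+u)$ at $0$. The \emph{chart} of the link is the polynomial automorphism
\[\chi_t(X,Y)=\big(z_t+\gamma_tX,\ P_t(\gamma_tX)+\omega_tY/b\big).\]
A \emph{chain} is a sequence of links with consecutive indices such that $\sw_{t+1}^-=\sw_t$, $z_{t+1}^-=z_t$ and $z_t^+=z_{t+1}$.
\end{definition}

The Jacobian of $\chi_t$ is $J_t/b$. So if $|\sw_t|=n_t$, then $\chi_{t+1}^{-1}\circ f_p^{n_t+1}\circ\chi_t$ is a polynomial automorphism of Jacobian $1$.

\begin{lemma}\label{normal}
Consider a link of large index $t$, and numbers $\theta_t,c_t,\varrho$, such that:
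\begin{itemize}
\item[(i)] $e^{-t}\le|\gamma_t^3/J_t|=O(1)$ and $|\theta_t|,|c_t|\le t$;
\item[(ii)] $|\Phi_t(z_t)-\omega_tc_t|+|\Phi_t'(z_t)-\omega_t\theta_t/\gamma_t|\le|\gamma_t|^3$;
\item[(iii)] $\sigma_{\sw_t}(z_t,z_t^+)\varrho/\omega_t-1$ is negligible.
\end{itemize}
Put $\alpha_t=\Phi_t''(z_t)\gamma_t^3/(2J_t)$ and $X'=\alpha_tX^2+\theta_tX+c_t-Y$. For $|X|,|Y|\le t$ the following holds.
\begin{enumerate}
\item If $|\varrho|\le1$ and $\varrho X'$ is small, then $f_p^{|\sw_t|+1}\circ\chi_t(X,Y)=(v,B_{\sw_t}(z_t+\gamma_tX,v))$, where $v=z_t^++\varrho\big(X'+O(\varrho X'^2)+\text{negligible}\big)$.
\item Suppose that the link is followed in a chain by a link satisfying {\rm(i)}, that $|\sw_t|=n_t$ and that $\varrho=\gamma_{t+1}$. Then
\[\chi_{t+1}^{-1}\circ f_p^{n_t+1}\circ\chi_t(X,Y)=(X',X)+\text{negligible}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
By (i), $\gamma_t$ is negligible, and so is $\gamma_t^3/\omega_t=\gamma_t^4/J_t$. Put $u=\gamma_tX$, $x=z_t+u$ and $\sigma=\sigma_{\sw_t}(z_t,z_t^+)$. The second coordinate of $f_p\circ\chi_t(X,Y)$ is $x$. By (ii), its first coordinate is
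\begin{align*}
p(x)-bP_t(u)-\omega_tY&=A_{\sw_t}(x,z_t^+)+\Phi_t(x)-\omega_tY+O(u^3)\\
&=A_{\sw_t}(x,z_t^+)+\omega_t(X'+\text{negligible}).
\end{align*}
By Lemma \ref{words}(3), the derivative of $u'\mapsto A_{\sw_t}(x,z_t^++u')$ is $\sigma(1+O(|u|+|u'|))$. By (iii), this first coordinate is thus $A_{\sw_t}(x,v)$ for some $v=z_t^++u'$ of the stated form. This proves (1).

In case (2), $u'/\gamma_{t+1}-X'$ is negligible. By Lemma \ref{words}(1),(3),
\[B_{\sw_t}(x,z_{t+1}+u')-P_{t+1}(u')=b^{n_t}\sigma u\,(1+\text{negligible})+O(u'^3).\]
Divide by $\omega_{t+1}/b$. The last term becomes negligible. The first becomes $X$ up to a negligible error, by (iii) and because $b^{n_t+1}\gamma_t\omega_t=\gamma_{t+1}\omega_{t+1}$.
\end{proof}

Put $H(X,Y)=(X^2-Y,X)$. Let $\Gamma$ consist of $H$ and of all the affine maps of determinant $1$ over $\F$.

\begin{lemma}\label{algebra}
\begin{enumerate}
\item Every affine map in $\Gamma$ is a composition of four maps $(\theta X+c-Y,X)$ with $\theta,c\in\F$. These coefficients can be taken bounded on compact families.
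\item If $\alpha=s^3$ with $s\in\F^*$, and $\Lambda=\operatorname{diag}(s,1/s)$, then $(\alpha X^2-Y,X)=\Lambda\circ H\circ\Lambda$.
\item Every polynomial automorphism of Jacobian $1$ is a locally uniform limit of compositions of elements of $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
The product of four linear maps $(\theta_iX-Y,X)$ is
\[\begin{pmatrix}1&\theta_4\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\theta_3&1\end{pmatrix}\begin{pmatrix}1&\theta_2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\theta_1&1\end{pmatrix}.\]
A suitable $\theta_1\in\{0,1\}$ reduces to a matrix with nonzero lower left entry, which is a product of the first three factors, with coefficients depending continuously on it. The constants $c$ of the last two maps produce any translation. This proves (1). Item (2) is a computation.

Compositions of elements of $\Gamma$ include $(X+Y^2,Y)$ and all its unimodular linear conjugates. So they include the Hamiltonian flows of the functions $cL^3$, where $c\in\F$ and $L$ is a linear form over $\F$. We use the basic lemma of Anders\'en--Lempert theory \cite[\S4.8]{Fo}: if a complete holomorphic vector field lies in the real Lie algebra generated by some complete holomorphic fields, then its time-one map is a locally uniform limit of compositions of their flows.

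The functions $cL^3$ span the cubic forms, and $\{XY^2,Y^k\}=kY^{k+1}$. Hence all the shears $(X+P(Y),Y)$ are limits of compositions of elements of $\Gamma$. By Jung's theorem, these shears and the affine maps generate the group in (3).
\end{proof}

\section{Parameter selection}\label{sec4}

We build links on two \emph{tracks} $i=0,1$, with one link of each index $t\ge T_0$ on each track. Here $T_0$ is a large multiple of $10$. The link of index $t$ on track $i$ is located at the fold $F_{iq'+r}$, where $1\le r\le q'$ and $r\equiv t\bmod q'$. Each track is a succession of chains. We omit $i$ from the notation, and put
\[\delta_t=\exp(-\beta^{-10}n_t/20).\]

\subsection{The inductive step}
At a time $T\in10\Z$, we have a polynomial $p\in\cU$, the links of index at most $T$, and their coefficients $\theta_t,c_t$. The link of index $T$ is provisional: its outgoing word is a word $\sfs_T$ of length $\lfloor n_{T-10}/10\rfloor$, and $z_T^+=\theta_T=c_T=0$. The links with $T-q'<t\le T$ are called \emph{active}. They are located at distinct folds and satisfy
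\begin{equation}\label{eq}
\Phi_t(z_t)=\omega_tc_t,\qquad \Phi_t'(z_t)=\omega_t\theta_t/\gamma_t .
\end{equation}
Each track now receives an \emph{instruction}. This is either an element $g\in\Gamma$, or an \emph{exit} with a small parameter $\varrho_0\in\F^*$. We pass to time $T+10$ in four stages.

\smallskip\noindent{\bf Stage 1: Tangencies.} For $T<t\le T+10$, apply Lemma \ref{gap} to the current $p$, at the fold of the link $t$, with $m=\lfloor n_T/10\rfloor$. This gives words $\su_t,\sfs_t$. Let $z_t$ be the critical point of \eqref{crit}.

\smallskip\noindent{\bf Stage 2: Words and scales.} Suppose first that the instruction is $g\in\Gamma$. Put $\eta_t=1$ if $g=H$ and $t=T+5$, and $\eta_t=e^{-t}$ otherwise. For $t=T,\dots,T+9$ in turn, choose a word $\sw_t=\sfs_t\mathsf m_t\su_{t+1}$ of length $n_t$ such that
\begin{equation}\label{scale}
\gamma_{t+1}:=\frac{\omega_t}{\sigma_{\sw_t}(z_t,z_{t+1})}\quad\text{satisfies}\quad 1\le\frac{|\gamma_{t+1}^3|}{\eta_{t+1}|J_{t+1}|}\le(2\kappa)^3 .
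\end{equation}
Let us check that this is possible. By \eqref{const}, the required value of $-\log|\sigma_{\sw_t}|$ is $n_t\log(\sqrt\kappa M)+O(t)$. The word $\mathsf m_t$ contains at least four fifths of the letters. By Lemma \ref{words}(4), this value is not reached if all the letters of $\mathsf m_t$ are slow, and it is exceeded if all are fast. Changing one letter changes $|\sigma_{\sw_t}|$ by a factor of at most $2\kappa$, so some intermediate word works. The new links extend the chain, and the link $T+10$ is provisional with outgoing word $\sfs_{T+10}$.

For an exit we do the same for $t\le T+8$, with $\eta_t=e^{-t}$, and end the chain at the link $T+9$. We set $z_{T+9}^+=x_O$ (its current value) and $\sw_{T+9}=\sfs_{T+9}0^k$. We choose $k$ such that
\[\varrho:=\omega_{T+9}/\sigma_{\sw_{T+9}}(z_{T+9},z^+_{T+9})\quad\text{satisfies}\quad 1\le|\varrho/\varrho_0|\le2M .\]
We only allow $|\varrho_0|\ge e^{-T}$, so $k$ is comparable to $n_T$. The provisional link $t=T+10$ then \emph{starts a new chain}: its incoming word is $0^{n_t^2}\su_t$, and we take $z_t^-=0$ and $|\gamma_t|^3=e^{-t}|J_t|$.

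\smallskip\noindent{\bf Stage 3: Coefficients.} For an exit, put $g=\operatorname{diag}(\varrho_0/\varrho,\varrho/\varrho_0)$. Consider the ten maps
\[H_t(X,Y)=(\bar\alpha_tX^2+\theta_tX+c_t-Y,\ X),\qquad T\le t\le T+9.\]
Here $\bar\alpha_t=0$, except when $g=H$ and $t=T+5$. In that case $\bar\alpha_t$ is the current value of $\alpha_t$, which is bounded away from $0$ and $\infty$. We take $\theta_t=c_t=0$ for $t\in\{T,T+5,T+10\}$. By Lemma \ref{algebra}(1),(2), we can choose the two remaining groups of four maps so that
\[H_{T+9}\circ\cdots\circ H_T=g .\]
The coefficients are bounded in terms of $g$ alone, and uniformly for exits. We allow an instruction at time $T$ only if this bound is at most $T$. Each instruction is thus allowed at all large times, and the identity is always allowed.

\smallskip\noindent{\bf Stage 4: Correction.} We restore \eqref{eq} for the links with $T+10-q'<t\le T+10$, on both tracks. The equations with $t<T$ have not been affected. For $T\le t\le T+10$ they hold up to an error of at most $\delta_T$. This follows from Lemmas \ref{gap} and \ref{words}(5), since the right-hand sides of \eqref{eq} are at most $e^{-\ell n_t/3+O(t)}$.

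We take as unknowns the points $z_t$ of these links and the coefficients $\nu_j$ of a perturbation $p+\sum\nu_je_j$, with one $\nu_j$ for the fold of each of them. We divide the second equation of \eqref{eq} by $2Q$. On a ball of fixed radius around the current data, the differential of this system is $1/2$-close to the identity for the supremum norm. Indeed:
\begin{itemize}
\item the derivatives in the $\nu_j$ are controlled by \eqref{ej} and Lemma \ref{words}(2);
\item $\Phi_t'(z_t)$ is small, and $\Phi_t''/(2Q)$ is $1/Q$-close to $1$;
\item the derivatives in $z_{t\pm1}$ are small, because the words are long.
\end{itemize}
So the system has a solution over $\F$ which is $2\delta_T$-close to the current data. We replace $p$ and the $z_t$ by this solution. The words, scales and coefficients are never modified afterwards, except for the provisional ones. This ends the step.

\smallskip
To begin the construction at time $T_0$, take any $p_0\in\cU$. On each track, start a new chain with a link of index $T_0$, using Lemma \ref{gap} with $m=\lfloor n_{T_0-10}/10\rfloor$, and apply Stage 4. The total displacement of the data after time $T$ is $O(\delta_T)$. Hence, for large $T_0$, the polynomials stay in $\cU$ and the points $z_t$ stay in their folds, whatever the allowed instructions.

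\subsection{The limit of a run}
A \emph{run} is an infinite sequence of such steps. Along a run, the polynomial converges and each $z_t$ is eventually constant. From now on $p$, $z_t$ and $\chi_t$ denote the limit data, and $f=f_p$.

\begin{proposition}\label{block}
Let $R>0$. The following estimates hold on $\D_R^2$, uniformly over all runs, for $T$ large in terms of $R$ and of the instruction given to a track at time $T$.
\begin{enumerate}
\item If the instruction is $g\in\Gamma$, then for some $N\ge n_T$,
\[|\chi_{T+10}^{-1}\circ f^N\circ\chi_T-g|\le C(g,R)\,e^{-T}.\]
\item If it is an exit, and $\varrho_0$ is small in terms of $R$, then for some $N\ge n_T$,
\[f^N\circ\chi_T(X,Y)=\psi_p\big(\varrho_0X+O_R(\varrho_0^2)\big)+o(1)\qquad\text{as }T\to\infty .\]
\end{enumerate}
\end{proposition}
\begin{proof}
We check the assumptions of Lemma \ref{normal} for $T\le t\le T+9$. Condition (i) holds by construction.

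The equations \eqref{eq} hold exactly as long as the link $t$ is active. Afterwards the data move by $O(\delta_{t+q'-10})$. The quantities $\Phi_t(z_t)$ and $\Phi_t'(z_t)$ are uniformly Lipschitz functions of the data. By \eqref{defq} we have $\delta_{t+q'-10}\le e^{-3\ell n_t/2}$, whereas $|\gamma_t|^3=e^{-\ell n_t+O(t)}$. This gives (ii).

Condition (iii) is an exact equality at Stage 2. Afterwards the data move by $O(\delta_T)$, and $|\sw_t|=O(n_T)$. So (iii) follows from Lemma \ref{words}(3). For the same reason, and by \eqref{scale}, we have $\alpha_t=\bar\alpha_t+O(e^{-t})$. Composing the estimates of Lemma \ref{normal}(2) gives (1).

For an exit, use Lemma \ref{normal}(2) for the first nine links and Lemma \ref{normal}(1) for the last. The first coordinate of $f^N\circ\chi_T(X,Y)$ is $v=x_O+\varrho_0X+O_R(\varrho_0^2)+o(1)$. The word $\sw_{T+9}$ ends with $k$ zeros, and $k\to\infty$. So the second coordinate is $B_\infty(v)+o(1)$. Finally, $(v,B_\infty(v))=\psi_p(\zeta)$ with $\zeta=v-x_O+O((v-x_O)^2)$.
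\end{proof}

\subsection{Proof of Theorem \ref{main}}
Call a chain \emph{idle} if it is infinite and receives only the identity as an instruction. If its first index is $t_0$, its \emph{entrance} is the open set $\chi_{t_0}(\D^2)$. Consider the runs in which each track ends with an idle chain. Let $\cS$ be the set of triples formed by the limit polynomial of such a run and the two entrances, in either order. We always take $T_0$ so large that the errors of Proposition \ref{block}(1), for $g=\mathrm{id}$ and $R=4$, have a very small sum.

\smallskip\noindent{\bf Property $(\mathbf H_1)$.} Starting from any $p_0\in\cU$ and giving only the identity, we get a limit which is $O(\delta_{T_0})$-close to $p_0$. This proves density.

Let $t$ be the first index of a chain. The point $(z_t,\lim_kB_{0^k\su_t}(0,z_t))$ belongs to $\F^2$ and to the unstable manifold of $O_p$. By Lemma \ref{words}(5), it differs from $\chi_t(0,0)$ by a vertical vector of length at most $8e^{-n_t^2}$, which is smaller than $|\omega_t|$. So it lies in the entrance.

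\smallskip\noindent{\bf Property $(\mathbf H_2)$.} Consider a triple $(p,E,E')\in\cS$, a run which defines it, and data $n,C,C',h,\varepsilon$. Let $t_0$ be the first index of the chain with entrance $E$. For $T\ge t_0$ in $10\Z$, let
\[I_T=\chi_T^{-1}\circ f^{N(T)}\circ\chi_{t_0}\]
be the transition along this chain. It is a polynomial automorphism of Jacobian $1$. By Proposition \ref{block}(1) and Cauchy's inequalities, $I_T$ is $C^1$-close to the identity on $\D_2^2$, and it converges there uniformly to a map $I_\infty$. Consequently $I_T^{-1}\circ I_\infty\to\mathrm{id}$ uniformly on $\bar\D^2$.

Let $\Psi$ be a polynomial automorphism of Jacobian $1$ whose first component is the variable $h\circ f^{-n}\circ\chi_{t_0}$. Fix a large $T_1$ and apply Lemma \ref{algebra}(3) to $\Psi\circ I_{T_1}^{-1}$. We obtain a composition $G=g_r\circ\cdots\circ g_1$ of elements of $\Gamma$ such that $G\circ I_\infty$ is as close to $\Psi$ on $\bar\D^2$ as we wish. Let $G_1$ be its first component. Next fix a large $m$, and put $\varrho_0=\mu_p^{-m}$.

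Finally, let $T$ be large, and define a new run. It coincides with the old one up to time $T$. Then the track of $E$ receives the instructions $g_1,\dots,g_r$, an exit with parameter $\varrho_0$, and the identity forever. The other track receives only the identity. We mark the limit data of the new run with a tilde. Let $\tilde E$ be the entrance of the chain which corresponds to $E'$, and let $\tilde E'$ be that of the newly started chain. Then $(\tilde p,\tilde E,\tilde E')\in\cS$.

As $T\to\infty$, we have $\tilde p\to p$, and $\tilde\chi_t\to\chi_t$ for each fixed $t$ on both tracks. In particular $C'\subset\tilde E$ for large $T$. Also $\tilde I_{T'}\to I_{T'}$ for each fixed $T'$. The errors in Proposition \ref{block}(1) are summable uniformly over runs, so $\tilde I_T\to I_\infty$ on $\D_2^2$. Put $\Theta=\chi_{t_0}^{-1}\circ f^n$; it maps $C$ into $\D^2$. By Proposition \ref{block}, there is $N\ge n_T$ such that, uniformly on $C$,
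\[f_{\tilde p}^N=\psi_p\big(\mu_p^{-m}\,G_1\circ I_\infty\circ\Theta+O(\mu_p^{-2m})\big)+o(1).\]
The constant in $O(\cdot)$ depends on $G$, but not on $m$ or $T$. Applying $f_{\tilde p}^m$ gives
\[f_{\tilde p}^{N+m}=\psi_p\big(G_1\circ I_\infty\circ\Theta+O(\mu_p^{-m})\big)+o(1).\]
The function $G_1\circ I_\infty\circ\Theta$ is arbitrarily close to $h$ on $C$. Choosing $G$, then $m$, then $T$, we make $f_{\tilde p}^{N+m}$ $\varepsilon$-close to $\psi_p\circ h$ on $C$. \qed

\section{A general result on wandering components}\label{sec5}

We now prove Theorem \ref{thmB}. Let $f$ be a composition of H\'enon maps with Jacobian $b$, $|b|<1$. The idea that dissipation makes a recurrent curve normally attracting is classical in the study of periodic components; see \cite{LP}. We need the following non-uniform version.

\begin{lemma}\label{tube}
Let $\gamma:\D_2\to K$ be holomorphic, and put $\gamma_n=f^n\circ\gamma$ and $m_n=\min_{\bar\D}|\gamma_n'|$. If $m_0>0$ and $\frac1n\log m_n\to0$, then $\gamma(0)$ is an interior point of $K^+$.
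\end{lemma}
\begin{proof}
By Cauchy's inequalities, the maps $\gamma_n$ are uniformly $C^2$-bounded on $\bar\D$. For $z$ close to $\gamma(0)$, we write inductively
\[f^n(z)=\gamma_n(\zeta_n)+v_n,\qquad \zeta_0=0,\qquad d_n=\det(\gamma_n'(\zeta_n),v_n).\]
To define $\zeta_{n+1}$, decompose $v_n=a_n\gamma_n'(\zeta_n)+v_n^\perp$ orthogonally, and put $\zeta_{n+1}=\zeta_n+a_n$. Then $|a_n|\le|v_n|/m_n$ and $|v_n^\perp|\le|d_n|/m_n$.

As long as $\sum_{i\le n}|a_i|<1$ and $|v_n|\le1$, the vector $w_n=f^n(z)-\gamma_n(\zeta_{n+1})$ equals $v_n^\perp+O(a_n^2)$, and
\[v_{n+1}=Df(\gamma_n(\zeta_{n+1}))\,w_n+O(|w_n|^2).\]
The same differential maps $\gamma_n'(\zeta_{n+1})$ to $\gamma_{n+1}'(\zeta_{n+1})$ and has determinant $b$. Hence there is a constant $A$ such that
\[|d_{n+1}|\le|b||d_n|+A\frac{|v_n|^2}{m_n^2},\qquad |v_{n+1}|\le A\frac{|d_n|}{m_n}+A\frac{|v_n|^2}{m_n^2}.\]

Choose $\theta\in(|b|,1)$, then $s>0$ with $\theta e^{4s}<1$, then $c>0$ with $m_n\ge ce^{-sn}$ for all $n$. Put $A_1=(A/c+1)/\theta$. For small $\eta$, the bounds
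\[|d_n|\le\eta\theta^n,\qquad |v_n|\le A_1\eta\theta^ne^{sn}\]
pass from $n$ to $n+1$, because they imply $|v_n|^2/m_n^2\le(A_1/c)^2\eta^2\theta^n$. They also give $\sum|a_n|=O(\eta)<1$. They hold for $n=0$ when $z$ is close to $\gamma(0)$. So all such $z$ have bounded forward orbits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The closure of $\{f^n|U:n\ge0\}$ for locally uniform convergence is compact and metrizable, and the map $S:g\mapsto f\circ g$ acts continuously on it. Suppose that the theorem fails. We average the Dirac masses at $f^n|U$ over long intervals in which the times with $\diam f^n(C)\ge\varepsilon$ have a definite proportion. In the limit we get an $S$-invariant probability measure $\nu$. It is carried by the limit functions, and gives positive mass to the closed set $\{g:\diam g(C)\ge\varepsilon\}$.

Fix a countable dense family of affine maps $\iota:\D_2\to U$, and put $m_\iota(g)=\min_{\bar\D}|(g\circ\iota)'|$. Every non-constant $g$ has $m_\iota(g)>0$ for some $\iota$. So there is $\iota$ such that the invariant set $\{m_\iota>0\}$ has positive measure.

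On this set the function $\log m_\iota\circ S-\log m_\iota$ is bounded, since limit functions take values in the compact set $K$. By Birkhoff's theorem, $\frac1n\log m_\iota(S^ng)$ converges for almost every such $g$. By Poincar\'e's recurrence theorem, the limit is zero.

Thus Lemma \ref{tube} applies to $g\circ\iota$ for some limit function $g$, which therefore takes a value in a Fatou component. Infinitely many forward images of $U$ meet this component, and so coincide with it. This contradicts the assumption that $U$ is wandering.
\end{proof}

\end{document}
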